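# The quantum query complexity of AC⁰ is (1/2 + o(1))N

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct polynomial-size depth-3 circuits on $N$ bits that require $N/2-o(N)$ quantum queries. This improves the $\Omega(N/\log N)$ bound of Beame and Machmouchi and is optimal, including the leading constant. For every $\varepsilon>0$ we also give an explicit polynomial-size DNF that requires $(1/2-\varepsilon)N$ queries, which answers an open problem of Bun, Kothari and Thaler. DNFs with $N^{2+\delta}$ terms can require $\Omega(N)$ queries, while DNFs with $N^{2+o(1)}$ terms cannot. Finally, for every fixed depth we determine the exponent in the tradeoff between circuit size and quantum query complexity.

## 1. Introduction

Let $Q(f)$ be the number of quantum bit queries needed to compute $f:\{0,1\}^N\to\{0,1\}$ with error at most $1/3$. Circuits have unbounded fan-in AND and OR gates, with literals at the inputs. Their size is the number of gates. The width of a DNF is the largest number of literals in a term. Logarithms are to base 2.

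### 1.1 Previous results

**AC⁰.** Beame and Machmouchi [BM12] proved that testing surjectivity of a list of $n$ symbols takes $\Omega(n)$ queries. Each symbol occupies about $\log n$ bits, so this gives a depth-3 function with $Q=\Omega(N/\log N)$. They asked for a linear bound in the Boolean setting. To our knowledge, theirs has remained the best bound for AC⁰.

Surjectivity itself cannot give a linear bound. It has a formula with $O(n^2\log n)$ leaves, so its complexity is $O(N/\sqrt{\log N})$ by [Rei11]. For arbitrary functions, van Dam [vD98] proved $Q(f)\le N/2+O(\sqrt N)$.

**DNFs.** For every $\delta>0$, Sherstov [She22] constructed a DNF of constant width, depending on $\delta$, with approximate degree $\Omega(N^{1-\delta})$. The same lower bound follows for $Q$. Bun, Kothari and Thaler [BKT21, Open Problem 1] ask whether some polynomial-size DNF has $Q=\widetilde\Omega(N)$. They note that Troy Lee posed the problem earlier.

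**Size and depth.** Let $Q_d(N,G)$ be the largest quantum query complexity of a circuit with $N$ inputs, depth at most $d$ and size at most $G$. Childs, Kimmel and Kothari [CKK12] proved
$$Q_2(N,G)=O(N^{1/2}G^{1/4}).\tag{1}$$
Iterating [BKT21, Theorem 1] gives, for fixed $d$,
$$Q_d(N,G)\le N^{1/2}G^{1/2-2^{-d}}\operatorname{polylog}(NG).\tag{2}$$
For linear size, the known lower bounds were $\widetilde\Omega(N^{5/9})$ at depth 2, $\widetilde\Omega(N^{3/4})$ at depth 3, and $N^{1-2^{-\Omega(d)}}$ in general [CKK12]. As [BKT21] point out, these do not match (2) at any fixed depth $d\ge2$. They conjecture that some linear-size DNF requires $\Omega(N^{3/4})$ queries.

### 1.2 New results

All functions below are total. The statements hold for all $N$ that are sufficiently large in terms of the fixed parameters.

**Theorem 1 (the optimal bound for AC⁰).**

(a) For every fixed $d\ge3$ there is a polynomial-size depth-$d$ circuit $f$ with
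$$Q(f)\ \ge\ \frac N2-\frac{N}{(\log N)^{(d-2)/2}}.$$

(b) For every fixed $\varepsilon\in(0,1/2)$ there is a polynomial-size DNF $f$ of width $O(\varepsilon^{-2}\log N)$ with $Q(f)\ge(1/2-\varepsilon)N$.

(c) A DNF with the same lower bound and width $O(\varepsilon^{-4}\log N)$ can be constructed deterministically in time $N^{O_\varepsilon(1)}$.

With van Dam's upper bound, part (a) shows that the quantum query complexity of AC⁰ is $(1/2+o(1))N$, already at depth 3.

**Theorem 2 (the size threshold for DNFs).** Fix $\delta\in(0,1/2]$.

(a) There is a DNF with at most $N^{2+\delta}$ terms, of width $\lceil3\log N\rceil$, with $Q=\Omega_\delta(N)$.

(b) Every DNF with at most $N^{2+\delta}$ terms has $Q=O(\delta^{1/4}N)$, with an absolute implied constant. In particular, DNFs with $N^{2+o(1)}$ terms have $Q=o(N)$.

**Theorem 3 (all sizes and depths).** For every fixed $d\ge2$ and $\delta>0$, and all $G\geq 1$,
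$$Q_d(N,G)=\Omega\!\left(\min\{N,\ N^{1/2}G^{1/2-2^{-d}-\delta}\}\right).$$

This matches the exponent in (2). In particular, $Q_d(N,N)=N^{1-2^{-d}\pm o(1)}$. The case $d=2$ proves the conjecture of [BKT21] up to a factor $N^{o(1)}$. It also follows that, for every $\delta>0$, constant-depth circuits of size $N^{1+\delta}$ can require $\Omega(N)$ queries.

**Theorem 4 (constant width).** For every fixed $k>124$ there is a monotone DNF of width $k$ with $Q=\Omega_k(N^{1-124/k})$.

Ambainis's walk [Amb07] evaluates every width-$k$ DNF with $O_k(N^{1-1/(k+1)})$ queries. So the worst-case exponent at width $k$ is $1-\Theta(1/k)$.

The constructions are probabilistic, except for Theorem 1(c).

### 1.3 Method and credit

Our basic function tests whether the input satisfies at least one of polynomially many small linear systems over $\mathbb F_2$. We compare a uniform input with an input in which one system has been planted.

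After $t$ queries, the algorithm's state is a combination of characters of degree at most $t$. For each system we choose a family of characters that remain orthonormal under the planted distribution. To notice the planting, the algorithm must move amplitude across the boundary of that family. We arrange that any given query step rarely crosses it.

Theorem 1 uses families of minimum-weight coset representatives. Theorems 2–4 use a closure operation on an expanding hypergraph. A random threshold makes this closure stable under the addition of one vertex.

Several earlier ideas enter the proof.

- The hybrid argument originates in [BBBV97].
- Treating Fourier support as a record of queries is the viewpoint of Zhandry's compressed oracle [Zha19].
- Planted constraints with uniform marginals underlie the adversary bounds of Belovs and Špalek [BŠ13] and Belovs and Rosmanis [BR14]. See [Bel26, AKV26] for related recent work on $k$-sum and $k$-distinctness.
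- Closures in expanders are familiar from proof complexity [AR01]. Our monotonicity argument is the standard one for supermodular maximization [Top78].

### 1.4 Notation

We identify subsets of $[N]$ with vectors in $\mathbb F_2^N$ and write $\chi_S(x)=(-1)^{S\cdot x}$. Two sets are *adjacent* if they differ in exactly one element.

We use the Gilbert–Varshamov bound: for $0<\eta<1/2$ there is a binary linear code of length $k$, distance at least $\eta k$, and dimension at least $(1-H(\eta))k$. Here $H$ is the binary entropy. Greedy search finds such a code in time $2^{O(k)}$.

## 2. The planting lemma

Let $W\le\mathbb F_2^N$ be a subspace. A family $\mathcal G\subseteq\mathbb F_2^N$ is *$W$-separated* if no two distinct members of $\mathcal G$ differ by an element of $W$.

**Lemma 5.** For $e\in[M]$ let $X_e=a_e+W_e^\perp$ be an affine subspace of $\mathbb F_2^N$, and suppose $\sum_e2^{-\dim W_e}\le1/9$. Let $f$ be the indicator of $\bigcup_eX_e$. Suppose there is a random pair $(e,\mathcal G)$ with the following properties.

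1. The family $\mathcal G$ always contains $\emptyset$ and is $W_e$-separated.
2. For all adjacent $S,S'$ of size at most $R$, the probability that exactly one of them lies in $\mathcal G$ is at most $\gamma$.

Then $Q(f)\ge\min\{R,\ 1/(20\sqrt\gamma)\}$.

**Proof.** Consider an algorithm for $f$ with $T\le R$ queries and state space $\mathcal H$. In the Hadamard basis of the answer qubit, the query operator is
$$O_x=\sum_{i=0}^N\chi_{u_i}(x)P_i.$$
Here $u_0=\emptyset$, $u_i=\{i\}$ for $i\geq1$, and the $P_i$ are mutually orthogonal projectors summing to the identity.

Regard the state after $t$ queries as a function $\psi_t:\mathbb F_2^N\to\mathcal H$. Then $\psi_0$ is constant and $\psi_{t+1}=U_{t+1}O\psi_t$, where $(O\phi)(x)=O_x\phi(x)$ and the unitaries $U_t$ do not depend on $x$.

Every $\phi:\mathbb F_2^N\to\mathcal H$ has a Fourier expansion $\sum_S\chi_S\widehat\phi(S)$ with coefficients in $\mathcal H$. For $v\in\mathcal H$,
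$$O(\chi_SP_iv)=\chi_{S+u_i}P_iv.\tag{3}$$
Hence $\widehat\psi_t(S)=0$ whenever $|S|>t$.

Define a norm and a seminorm by
$$\|\phi\|^2=\mathbb E_{x\in\mathbb F_2^N}\|\phi(x)\|^2,\qquad \|\phi\|_e^2=\mathbb E_{x\in X_e}\|\phi(x)\|^2.$$
The operators $O$ and $U_t$ preserve both, because they are unitary at each $x$.

Fix $(e,\mathcal G)$. The mean of $\chi_{S+S'}$ on $X_e$ is zero unless $S+S'\in W_e$. Since $\mathcal G$ is $W_e$-separated,
$$\|\phi\|_e=\|\phi\|\quad\text{whenever }\widehat\phi\text{ is supported on }\mathcal G.\tag{4}$$

Let $\Pi$ delete the Fourier coefficients outside $\mathcal G$. It commutes with every operator on $\mathcal H$ that does not depend on $x$. Define the parts of the state that are about to leave and enter $\mathcal G$:
$$\alpha_t=\sum_{\substack{(S,i):\ S\in\mathcal G\\ S+u_i\notin\mathcal G}}\chi_SP_i\widehat\psi_t(S),\qquad
\beta_t=\sum_{\substack{(S,i):\ S\notin\mathcal G\\ S+u_i\in\mathcal G}}\chi_SP_i\widehat\psi_t(S).$$
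By (3), $O\Pi\psi_t-\Pi O\psi_t=O\alpha_t-O\beta_t$. Both $\alpha_t$ and $O\beta_t$ have Fourier support in $\mathcal G$, so (4) gives
$$\|O\alpha_t\|_e=\|\alpha_t\|_e=\|\alpha_t\|,\qquad \|O\beta_t\|_e=\|O\beta_t\|=\|\beta_t\|.$$

Put $D_t=\psi_t-\Pi\psi_t$. Then $D_0=0$ because $\emptyset\in\mathcal G$, and
$$D_{t+1}=U_{t+1}(OD_t+O\alpha_t-O\beta_t).$$
Therefore both $\|D_T\|$ and $\|D_T\|_e$ are at most
$$\Delta:=\sum_{t<T}\big(\|\alpha_t\|+\|\beta_t\|\big).$$

Let $P$ be the accepting projector. Every input in $X_e$ is accepted with probability at least $2/3$. A uniform input is accepted with probability at most $1/3+1/9=4/9$. Using (4) again,
$$\sqrt{2/3}\le\|P\psi_T\|_e\le\|P\Pi\psi_T\|_e+\Delta=\|P\Pi\psi_T\|+\Delta\le\tfrac23+2\Delta.\tag{5}$$

Now average over $(e,\mathcal G)$. The functions $\chi_SP_i\widehat\psi_t(S)$ do not depend on this pair. They are mutually orthogonal under the uniform distribution, and their squared norms sum to 1. For $t<T$, the nonzero ones have $|S|,|S+u_i|\le R$. Hypothesis 2 therefore gives
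$$\mathbb E\big[\|\alpha_t\|^2+\|\beta_t\|^2\big]\le\gamma.$$
By Cauchy–Schwarz, $\mathbb E\Delta\le T\sqrt{2\gamma}$. Thus (5) yields
$$T\ge\frac{\sqrt{2/3}-2/3}{2\sqrt{2\gamma}}>\frac1{20\sqrt\gamma}.\qquad\blacksquare$$

## 3. The optimal constant: proof of Theorem 1

Call $S$ *light* for $W$ if $|S\cap w|<|w|/2$ for every nonzero $w\in W$. Equivalently, $|S+w|>|S|$ for all such $w$. A light set is thus the unique smallest member of its coset. So the light sets form a $W$-separated family containing $\emptyset$.

Apply Lemma 5 with $e$ uniform and $\mathcal G$ the family of light sets for $W_e$. This gives the following.

**Corollary 6.** Let $N$ be large and $R\le N$, and suppose $\sum_e2^{-\dim W_e}\le1/9$. Suppose that every $S$ with $|S|\le R$ is light for all but an $N^{-3}$ fraction of the $W_e$. Then the indicator $f$ of $\bigcup_eW_e^\perp$ has $Q(f)\ge R$.

Indeed, we may take $\gamma=2N^{-3}$, and then $1/(20\sqrt\gamma)>N$.

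Throughout this section, put $m=\lceil5\log N\rceil$ and $L=4m$. Fix a linear code $C\le\mathbb F_2^L$ of dimension $m$ and distance at least $L/5$. It exists because $1-H(1/5)>1/4$.

Given disjoint blocks $B_1,\dots,B_L\subseteq[N]$, each of size $\ell$, define
$$W(B_1,\dots,B_L)=\Big\{\bigcup_{j:\,c_j=1}B_j\ :\ c\in C\Big\}.\tag{6}$$
This is a subspace of dimension $m$. Its nonzero members have size at least $L\ell/5$. An input $x$ is orthogonal to it exactly when the vector of block parities $\big(\bigoplus_{i\in B_j}x_i\big)_{j\le L}$ lies in $C^\perp$.

### 3.1 Random blocks: parts (a) and (b)

Let $4<\ell\le N/L$, $R=(1/2-\ell^{-1/2})N$ and $M=N^4$. Choose $W_1,\dots,W_M$ independently, each by applying (6) to uniformly random disjoint blocks.

Fix $S$ with $|S|\le R$. For each nonzero $c\in C$, the corresponding $w\in W_e$ is a uniformly random set of a fixed size, which is at least $4m\ell/5$. Hoeffding's inequality for sampling without replacement [Hoe63] gives
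$$\Pr\big[|S\cap w|\ge|w|/2\big]\le\exp(-2|w|/\ell)\le\exp(-8m/5)\le4^{-m}.$$
So $S$ fails to be light for $W_e$ with probability at most $2^{-m}$. By independence, it fails for $N$ or more indices $e$ with probability at most
$$(M2^{-m})^N\le N^{-N}.$$

There are at most $2^N$ sets $S$. Hence, for some choice of the subspaces, every $S$ with $|S|\le R$ fails for fewer than $N=N^{-3}M$ indices. Also $M2^{-m}\le1/N\le1/9$. Corollary 6 gives
$$Q(f)\ge(1/2-\ell^{-1/2})N,$$
where
$$f(x)=\bigvee_{e\in[M]}\ \bigvee_{\pi\in C^\perp}\ \bigwedge_{j=1}^L\Big[\bigoplus_{i\in B_{e,j}}x_i=\pi_j\Big].\tag{7}$$

**Part (b).** Take $\ell=\lceil\varepsilon^{-2}\rceil$. Membership in $W_e^\perp$ depends on $L\ell=O(\varepsilon^{-2}\log N)$ variables. So $f$ has a DNF of that width with at most $M2^{L\ell}=N^{O(1/\varepsilon^2)}$ terms.

**Part (a).** Take $q=\lceil\log N\rceil$ and $\ell=q^{d-2}$. The parity of $\ell$ bits and its negation have circuits of depth $d-1$ and size $O(\ell2^q)$, with an AND gate on top. To obtain them, take a $q$-ary tree of parities of height $d-2$, write its levels alternately as CNFs and DNFs, and merge adjacent layers of the same type.

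Substitute these circuits into (7). Their top gates merge with the AND over $j$. The two outer ORs form a single gate of fan-in $M2^{L-m}=N^{O(1)}$. The result has depth $d$ and polynomial size. $\blacksquare$

### 3.2 An explicit construction: part (c)

By discarding $O(\sqrt N)$ variables and halving $\varepsilon$, we may assume that $N$ is a perfect square. Index the variables by $\mathbb Z_N$.

A constant power of the lazy Gabber–Galil graph [GG81] gives an explicit $D$-regular graph on $N$ vertices, with $D=O(1)$, whose nontrivial normalized eigenvalues have absolute value at most $1/2$. Identify its vertices with $\mathbb Z_N$.

We use the expander Chernoff bound in the form of Healy [Hea08]. For a stationary random walk $v_1,\dots,v_K$ on this graph and any functions $g_1,\dots,g_K:\mathbb Z_N\to[0,1]$,
$$\Pr\Big[\Big|\sum_jg_j(v_j)-\sum_j\mathbb Eg_j\Big|\ge\zeta K\Big]\le2\exp(-\zeta^2K/8).\tag{8}$$

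Set
$$\ell=\lceil100/\varepsilon^2\rceil,\qquad K=L\ell,\qquad t=\lceil4\ell\log D\rceil+1.$$
A *seed* consists of a walk $(v_1,\dots,v_K)$ and an element $a\in\mathbb Z_N$. It determines the positions
$$p_{r,j}=v_j+(rK+j)a\pmod N\qquad(0\le r<t,\ 1\le j\le K).$$
Call the seed *valid* if these $tK$ positions are distinct.

For a fixed walk, a coincidence between two given positions is a linear congruence in $a$. Its coefficient is a nonzero integer of absolute value less than $tK$, so it has at most $tK$ solutions. Hence the fraction of invalid seeds is at most $(tK)^3/N\le1/2$.

For a valid seed $e$ and each $r$, split $p_{r,1},\dots,p_{r,K}$ into $L$ consecutive blocks of size $\ell$. Let $W_{e,r}$ be the resulting subspace (6), and put $W_e=\bigoplus_rW_{e,r}$. The summands have disjoint supports, so $\dim W_e=tm$. The number of valid seeds is $M\le N^2D^K$, while $2^{tm}\ge D^KN^5$. Thus $M2^{-tm}\le1/9$.

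Fix $S$ with $|S|\le(1/2-\varepsilon)N$. Also fix $a$, $r$ and a nonzero $c\in C$. Let $J\subseteq[K]$ consist of the indices in the blocks selected by $c$, so that $|J|\ge K/5$. Apply (8) with $\zeta=\varepsilon/5$ and
$$g_j(v)=[j\in J]\cdot[v+(rK+j)a\in S].$$
The probability that at least half of the indices $j\in J$ have $p_{r,j}\in S$ is at most
$$2\exp(-\varepsilon^2K/200)\le2\exp(-2m)\le2\cdot4^{-m}.$$

Take a union bound over $r$ and $c$, average over $a$, and condition on validity. For all but a fraction $4t2^{-m}\le N^{-3}$ of the valid seeds, $S$ is light for every $W_{e,r}$. Because the supports are disjoint, $S$ is then light for $W_e$.

Corollary 6 gives $Q(f)\ge(1/2-\varepsilon)N$. Membership in each $W_e^\perp$ depends on $tK=O(\varepsilon^{-4}\log N)$ variables. The code, the seeds and the satisfying local assignments can all be enumerated in time $N^{O_\varepsilon(1)}$. $\blacksquare$

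## 4. A stable closure on expanders

To reach nearly quadratic size we need Lemma 5 with $\gamma=O(1/M)$. The light sets of Section 3 do not provide this, since adding one element to $S$ can affect many constraints at once. We replace them using a closure operation that changes little on average.

Let $E_1,\dots,E_M$ be $k$-element subsets of $[n]$, and write $\Gamma(A)=\bigcup_{e\in A}E_e$. Call this hypergraph *$(h,s)$-expanding* if
$$|\Gamma(A)|\ge(k-s)|A|\quad\text{for all }A\subseteq[M]\text{ with }|A|\le h.$$
Here $h$ is an integer and $s>0$ is real.

**Lemma 7.** Suppose $k\le n/2$, $0<\beta\le1/2$ and $M2^k(2\beta)^s\le1/3$. Then there is an $(h,s)$-expanding hypergraph with $h=\lfloor\beta n/k\rfloor$.

**Proof.** Choose the edges independently and uniformly. Fix $A$ of size $a\le h$ and reveal the $ka$ vertices of its edges one at a time. Given the past, each repeats an earlier vertex with probability at most $ka/(n-k)\le2\beta$.

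Expansion fails for $A$ only if there are more than $sa$ repeats. This has probability at most $2^{ka}(2\beta)^{sa}$. The total failure probability is at most $\sum_{a\ge1}(M2^k(2\beta)^s)^a\le1/2$. $\blacksquare$

**Lemma 8 (stable closure).** Suppose the hypergraph is $(h,s)$-expanding, with $h\ge2$. To each $\theta\in[k-3s,k-2s]$ and each $B\subseteq[n]$ with $|B|\le sh/2$, one can assign a set $A_\theta(B)\subseteq[M]$ such that:

1. $A_\theta(\emptyset)=\emptyset$.
2. If $|E_e\cap B|\ge3s$, then $e\in A_\theta(B)$.
3. If $B,B'$ are adjacent and $\theta$ is uniform, then $\mathbb E_\theta\,|A_\theta(B)\triangle A_\theta(B')|\le1/s$.

**Proof.** Define
$$V_\theta(B,A)=\theta|A|-|\Gamma(A)\setminus B|,\qquad \Phi_B(\theta)=\max_{|A|\le h}V_\theta(B,A).$$

*Maximizers are small.* The empty set has value 0. For $|A|\le h$, expansion and $\theta\le k-2s$ give $V_\theta(B,A)\le|B|-s|A|$. So every maximizer satisfies
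$$|A|\le|B|/s\le h/2.\tag{9}$$

*There is a largest maximizer, and it is monotone in $B$.* For $B\subseteq B'$ and all $A,A'$,
$$V_\theta(B,A)+V_\theta(B',A')\le V_\theta(B,A\cap A')+V_\theta(B',A\cup A').\tag{10}$$
To check this, note that the terms involving $\theta$ agree, and compare the cost of each vertex $v$ on the two sides.

- A vertex in $B$ costs nothing on either side.
- For $v\in B'\setminus B$, use $\Gamma(A\cap A')\subseteq\Gamma(A)$.
- For $v\notin B'$, use $\Gamma(A\cap A')\subseteq\Gamma(A)\cap\Gamma(A')$ and $\Gamma(A\cup A')=\Gamma(A)\cup\Gamma(A')$.

Let $A$ and $A'$ be maximizers for $B$ and $B'$ respectively. By (9), $|A\cup A'|\le h$. Since $V_\theta(B,A\cap A')\le V_\theta(B,A)$, inequality (10) shows that $A\cup A'$ is a maximizer for $B'$.

Taking $B'=B$, we see that the union of all maximizers for $B$ is itself a maximizer. Call it $A_\theta(B)$. Taking general $B'\supseteq B$, we get $A_\theta(B)\subseteq A_\theta(B')$.

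*Properties 1 and 2.* Property 1 follows from (9). If $|E_e\cap B|\ge3s$, then $|E_e\setminus B|\le\theta$. Adding $e$ to a maximizer therefore does not lower its value, and leaves its size at most $h/2+1\le h$. So $e\in A_\theta(B)$.

*Property 3.* Let $B'=B\cup\{v\}$. For every $\theta$,
$$0\le\Phi_{B'}(\theta)-\Phi_B(\theta)\le1.$$
The function $\Phi_B$ is a maximum of finitely many affine functions. Its derivative equals $|A_\theta(B)|$ at all but finitely many points, and likewise for $B'$. By monotonicity,
$$\int_{k-3s}^{k-2s}|A_\theta(B')\triangle A_\theta(B)|\,d\theta=\Big[\Phi_{B'}(\theta)-\Phi_B(\theta)\Big]_{k-3s}^{k-2s}\le1.$$
The interval has length $s$. $\blacksquare$

We now place a code on each edge. The input is a matrix $x\in\mathbb F_2^{n\times b}$, still queried one bit at a time. The case $b>1$ is needed only for Theorem 4.

**Proposition 9.** Let $E_1,\dots,E_M$ be $(h,s)$-expanding, with $h\ge2$. Let $C\le\mathbb F_2^k$ have dimension $m$ and distance at least $6s$, and suppose $2^{bm}\ge9M$.

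Let $W_e$ consist of the matrices that vanish outside the rows $E_e$ and whose columns, restricted to $E_e$, all lie in $C$. For any shifts $a_e$, the indicator $f$ of $\bigcup_e(a_e+W_e^\perp)$ satisfies
$$Q(f)\ge\min\{sh/2,\ \sqrt{sM}/20\}.$$

**Proof.** We have $\dim W_e=bm$, so the density hypothesis of Lemma 5 holds. For a matrix $S$, let $|S|$ be its Hamming weight and $\operatorname{row}(S)$ its set of nonzero rows. Put $R=sh/2$. Choose $e$ and $\theta$ independently and uniformly, and let
$$\mathcal G=\{S:\ |S|\le R,\ e\notin A_\theta(\operatorname{row}(S))\}.$$

By Lemma 8(1), $\mathcal G$ contains zero. By Lemma 8(2), each member has fewer than $3s$ nonzero rows in $E_e$. Every nonzero member of $W_e$ has at least $6s$ nonzero rows in $E_e$. So $\mathcal G$ is $W_e$-separated.

If $S,S'$ are adjacent, their row sets are equal or adjacent. By Lemma 8(3), Lemma 5 applies with $\gamma=1/(sM)$. $\blacksquare$

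## 5. DNFs: proofs of Theorems 2 and 4

### 5.1 Proof of Theorem 2(a)

Choose $\eta\in(0,1/2)$ with $H(\eta)\le\delta/4$. Set
$$n=N,\quad b=1,\quad M=N^2,\quad k=\lceil3\log N\rceil,\quad s=\eta k/6,\quad \beta=\tfrac12\,8^{-6/\eta}.$$
Then $M2^k(2\beta)^s\le4^k8^{-k}\le1/3$. Lemma 7 gives an $(h,s)$-expanding hypergraph with $h=\lfloor\beta N/k\rfloor$.

Take a Gilbert–Varshamov code of distance at least $\eta k=6s$. Its dimension $m$ satisfies $k-m\le\delta k/4\le\delta\log N$. In particular, $2^m\ge N^{5/2}\ge9M$. Proposition 9 gives
$$Q(f)\ge\min\{sh/2,\ N\sqrt s/20\}=\Omega_\delta(N).$$

Each constraint involves $k$ variables and has $2^{k-m}\le N^\delta$ satisfying assignments to them. Listing these assignments gives a width-$k$ DNF with at most $N^{2+\delta}$ terms. $\blacksquare$

**Remark.** These DNFs can be chosen to have approximate degree only $O(\sqrt{N\log N})$. Choose the shifts $a_e$ independently and uniformly, and put $t=\lfloor2N/\log N\rfloor+1$. A fixed input satisfies $t$ or more constraints with probability at most $(M2^{-m})^t\le N^{-t/2}<2^{-N}$. So for some choice of shifts, every input satisfies fewer than $t$ constraints.

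The number of satisfied constraints is a real polynomial of degree at most $k$. Composing it with the Chebyshev approximation to $[z\geq1]$ on $\{0,\dots,t\}$ gives an approximation to $f$ of degree $O(k\sqrt t)=O(\sqrt{N\log N})$. Thus approximate degree cannot prove the linear lower bound for these functions.

### 5.2 Proof of Theorem 2(b)

We use (1) and two further known algorithms.

- **Guessing** (Lin and Lin [LL16]). Suppose a decision tree has depth at most $T$, and a guess for the answer is attached to each node. Suppose every input causes at most $g$ wrong guesses, where $g\ge1$. Then the leaf reached by the input can be found with bounded error using $O(\sqrt{Tg})$ quantum queries.

- **The Johnson-graph walk** ([Amb07], in the form of [MNRS11]). For $k<r\le N/2$, every width-$k$ DNF can be evaluated with
$$O\Big(r+\sqrt r\,\big(N/(r-k)\big)^{k/2}\Big)\tag{11}$$
queries, with an absolute implied constant. Here the setup cost is $r$, the update cost is $O(1)$, the checking cost is zero, and the spectral gap is $\Omega(1/r)$. On a positive input, the marked fraction is at least $((r-k)/N)^k$.

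Put $\alpha=\delta^{1/4}$. We may assume $\alpha\le1/5$, since otherwise $N$ queries suffice. Let $k=\lceil\alpha^2\log N\rceil$.

The first stage is a variant of the pruning in [CKK12]. Consider a decision tree that maintains the DNF restricted by the answers so far. Call a surviving term *wide* if it still has more than $k$ literals. While there are more than $N^{2-\delta}$ wide terms, the tree selects a literal occurring in the most wide terms, guesses that it is true, and queries its variable.

The number of wide terms never increases. The selected literal occurs in at least a $k/(2N)$ fraction of them, and a wrong guess deletes all of those. So the number of wrong guesses is at most
$$1+\frac{2N}{k}\cdot2\delta\ln N=O(\alpha^2N).$$
The tree has depth at most $N$. Its leaf can therefore be found with $O(\alpha N)$ quantum queries.

At that leaf, (1) evaluates the OR of the wide terms with $O(N^{1-\delta/4})$ queries.

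For the other terms, use (11) with $r=\lceil2\alpha N\rceil$. For large $N$ we have $N/(r-k)\le1/\alpha$. Since $\alpha^2\log(1/\alpha)\le1/2$, we also have $\alpha^{-k}\le\sqrt N/\alpha$. The cost is therefore $O(\alpha N+N^{3/4})$.

Repeat each of the three stages a constant number of times to make the total error at most $1/3$. For large $N$, the total cost is $O(\alpha N)$. $\blacksquare$

### 5.3 Proof of Theorem 4

Since $H(1/10)<1/2$, there is a code of length $k$, distance at least $k/10$ and dimension $m\ge k/2$. For large $n$, set
$$M=n^2,\qquad s=k/60,\qquad \beta=\tfrac12(3\cdot2^kn^2)^{-1/s},\qquad b=\Big\lceil\tfrac2k\log(9n^2)\Big\rceil.$$
Then $\beta=\Theta_k(n^{-120/k})$, and the hypotheses of Lemma 7 and Proposition 9 hold. We obtain a function $f$ on $n\times b$ matrices with $Q(f)=\Omega_k(n^{1-120/k})$.

Introduce a variable $y_{v,z}$ for each $v\in[n]$ and $z\in\mathbb F_2^b$. Encode $x$ by setting $y_{v,z}=1$ exactly when row $v$ of $x$ equals $z$. Every constraint depends on $k$ rows. So there is a monotone width-$k$ DNF $g$ with $g(y(x))=f(x)$.

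A query to $y(x)$ can be simulated with $2b$ queries to $x$. Hence
$$Q(g)=\Omega_k(n^{1-120/k}/\log n).$$
The DNF has $n2^b=\Theta_k(n^{1+4/k})$ variables. Choose the largest $n$ for which this number is at most $N$, and pad with unused variables. The theorem follows from the strict inequality
$$\frac{1-120/k}{1+4/k}>1-\frac{124}k.\qquad\blacksquare$$

## 6. All depths: proof of Theorem 3

We apply the composition argument of [CKK12] to Theorem 2(a). Bun, Kothari and Thaler [BKT21] observed that a hard quadratic-size DNF was the ingredient this argument lacked.

All circuits in this section are layered, with alternating gate types. Let $f$ and $g$ be such circuits, with $n_f,n_g$ inputs, sizes $G_f,G_g$ and depths $d_f,d_g$. There is then such a circuit with
$$\begin{gathered}O(n_fn_g)\text{ inputs},\qquad\text{size }O(G_f+n_fG_g),\\ \text{depth }d_f+d_g-1,\qquad Q=\Omega(Q(f)Q(g)).\end{gathered}\tag{12}$$

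To construct it, make both circuits monotone by replacing negated variables with fresh variables. This does not decrease $Q$. If necessary, exchange AND and OR throughout $g$, so that its top gate has the same type as the bottom gates of $f$. This preserves $Q(g)$. Substitute disjoint copies of $g$ for the inputs of $f$, and merge the two layers of the same type. The query bound is the composition theorem $Q(f\circ g)=\Theta(Q(f)Q(g))$ for Boolean functions [HLŠ07, Rei11].

Fix a small $\delta'>0$. Put $\lambda=1/(2+\delta')$ and $a_d=1-(1-\lambda)^{d-1}$. Then
$$a_2=\lambda,\qquad a_{d+1}=a_d+\lambda(1-a_d).$$

**Claim.** For each fixed $d\ge2$ and all $n$, there is a depth-$d$ circuit with $O(n)$ inputs, size $O(n^{1/a_d})$ and $Q=\Omega(n)$.

For $d=2$ this is Theorem 2(a). For the step from $d$ to $d+1$, put
$$Z=n^{1/a_{d+1}},\qquad u=\lceil Z^{a_d}\rceil,\qquad v=\lceil Z^{\lambda(1-a_d)}\rceil.$$
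Then $uv=\Theta(n)$. Apply (12) with the depth-$d$ circuit for $u$ on the outside and the DNF for $v$ on the inside. The result has depth $d+1$, $O(n)$ inputs and $Q=\Omega(n)$. Its size is
$$O(u^{1/a_d}+uv^{1/\lambda})=O(Z).$$
This proves the claim.

Now let $N$ and $G$ be given. Put $n=\lfloor c\min\{N,G^{a_d}\}\rfloor$ for a sufficiently small constant $c>0$.

If $n\ge1$, apply (12) to the circuit from the claim and a single gate of fan-in $\Theta(N/n)$. That gate has quantum query complexity $\Theta(\sqrt{N/n})$. With suitable constants, the result has depth $d$, at most $N$ inputs and at most $G$ gates. It satisfies
$$Q=\Omega\big(n\sqrt{N/n}\big)=\Omega\big(\min\{N,\ N^{1/2}G^{a_d/2}\}\big).$$
If $n=0$, then $\min\{N,G^{a_d}\}$ is bounded by a constant, and $\mathrm{OR}_N$ gives the same bound.

Finally, $a_d/2\to1/2-2^{-d}$ as $\delta'\to0$. $\blacksquare$
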